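\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Fol}{\operatorname{Fol}}

\title{Piecewise affability and hyperfiniteness \\
for groups with single exponential F{\o}lner function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group whose F{\o}lner function is at most
$\exp(n^C)$ for some $C$. For every free minimal action of $G$ on a Cantor set
we find finitely many minimal homeomorphisms such that each $G$-orbit is an
orbit of one of them. We also prove that every Borel action of $G$, free or not,
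is hyperfinite. This answers Weiss's question for the groups generated by bounded
automata and for a family of finitely generated infinite simple groups.
\end{abstract}

\section{Introduction}

This paper concerns the conjecture that every free minimal action of a countable
amenable group on a Cantor set is orbit equivalent to an action of $\Z$.
Giordano, Putnam and Skau classified minimal $\Z$-actions and minimal AF
equivalence relations up to orbit equivalence in \cite{GPS1}. Using their
absorption theorem \cite{GPS2}, Matui \cite{M1} verified the conjecture for
$\Z^2$-systems which extend a product of two $\Z$-systems. The four authors
then proved it for $\Z^2$ and for $\Z^d$ \cite{GMPS1,GMPS2}.

The Borel counterpart of the conjecture is the question of Weiss \cite{W}: is
every Borel action of an amenable group hyperfinite? Positive answers were given
for groups of polynomial growth \cite{JKL}, for abelian and locally nilpotent
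groups \cite{GJ,SS} and for polycyclic groups \cite{CJMST}. Bernshteyn and Yu
\cite{BY} treated graphs of polynomial growth. Greb\'{\i}k, Marks, Rozho\v{n} and
Shinko \cite{GMRS} reached growth $\exp(O(r^\gamma))$ with $\gamma\approx0.15$,
and described $\Z\wr\Z$ as the next test case. All these results depend on a
special algebraic structure or on slow volume growth.

We assume only a quantitative form of amenability. Let $\Sigma$ be a finite
symmetric generating set of $G$. Write $\Fol(n)$ for the least size of a non-empty
finite set $F\subset G$ with $|Fs\setminus F|\leq|F|/n$ for all $s\in\Sigma$.
We consider groups satisfying one of the following conditions.
\begin{itemize}
\item[(F)] There is $C$ such that $\Fol(n)\leq\exp(n^C)$ for all $n\geq2$.
\item[(R)] There are $C>0$, $\gamma<1$ and a symmetric probability measure $\mu$
on $G$, whose support is a finite generating set containing $e$, such that
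$\mu^{*2n}(e)\geq\exp(-Cn^\gamma)$ for all $n\geq1$.
\end{itemize}
Our main theorem (Theorem \ref{main}) has two parts. First, for each free minimal
Cantor action of such a group there are minimal homeomorphisms
$\psi_1,\dots,\psi_q$, each moving points only within their $G$-orbits, such that
every $G$-orbit is an orbit of some $\psi_c$. Second, all Borel actions of the
group are hyperfinite. The theorem applies to $\Z\wr\Z^d$, to the Grigorchuk and
Basilica groups, and to the commutator subgroups of the topological full groups of
minimal subshifts of low complexity. Thus it includes groups of exponential growth
which are not elementary amenable, and among them simple groups.

The conjecture itself asks for $q=1$. We do not prove this, and we do not treat
amenable groups with faster F{\o}lner functions.

Here is the terminology. A \emph{Cantor minimal $G$-system} $(X,\phi)$ is a free
minimal action of $G$ on a Cantor set. Its orbit relation $\cR_\phi$ is an \'etale
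equivalence relation, with the topology of $X\times G$. An \'etale equivalence
relation is \emph{AF} if it is an increasing union of compact open subrelations.
Two equivalence relations are \emph{orbit equivalent} if a homeomorphism carries
one onto the other, and a relation is \emph{affable} if it is orbit equivalent to
an AF relation. We write $\cR[x]$ for the class of $x$, $\cR|Y$ for the
restriction to $Y$, and $\cR\vee\cQ$ for the relation generated by $\cR$ and $\cQ$.
A closed set is \emph{$\cR$-thin} if it is null for every $\cR$-invariant
probability measure. A Borel equivalence relation is \emph{hyperfinite} if it is
an increasing union of Borel equivalence relations with finite classes.

The core of the proof is in Section 2. At each of a sequence of scales we keep $q$
partitions into bounded sets. Call a point bad at a given scale if it lies near a
boundary in all $q$ partitions. Whenever this happens, the partitions at the next
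smaller scale are rebuilt around the point. We arrange that each scale is rebuilt
only finitely often near any point. It follows that no point can remain bad at all
large scales.

The random choice of pieces comes from ball carving \cite{LS,BY,GMRS}, and the
passage from partitions at separated scales to an exhaustion follows \cite{CJMST}.
To make the random choices deterministic on a graph of exponential growth, we
combine the method of conditional expectations with H\"older's inequality over a
fractional cover, in the spirit of Finner's inequality \cite{F}. Section 3 extends
the absorption technique of \cite{GPS2,M3} to relations which need not be \'etale.
Section 4 puts the two together.

\section{Graphs with polynomial Reiter radius}

In this section $X$ is a standard Borel space carrying a Borel graph of degree at
most $\Delta$, where $\Delta\geq2$. We write $d$ for the path metric and $B(x,r)$
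for the closed balls. Our standing assumption is the following.
\begin{itemize}
\item[(P)] There is an integer $A\geq1$ such that for every integer $n\geq2$ there
is a Borel map $x\mapsto\lambda_n^x$, where $\lambda_n^x$ is a probability measure
on $B(x,n^A)$ and $\|\lambda_n^x-\lambda_n^y\|_1\leq1/n$ for adjacent $x,y$.
\end{itemize}
Choices from finite sets are made by means of a Borel linear order on $X$. By
\cite{KST}, for each $r$ there is a finite Borel partition of $X$ such that
distinct points of the same part are at distance more than $r$. We call such a
partition \emph{$r$-separated}.

A \emph{weighted family of radius $D$} assigns to each $z\in X$, in a Borel way,
finitely many non-empty sets $S\subset B(z,D)$, called the \emph{pieces with centre
$z$}. Each piece has a weight $m(S)>0$, and the weights of the pieces with a given
centre have sum at most $1$. Pieces with different centres are regarded as
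different. A piece \emph{cuts} a set if it meets the set without containing it.

\begin{lem}\label{pieces}
There is an integer $\beta\geq1$, depending only on $A$, with the following
property. For all integers $r,n\geq2$ there is a weighted family of radius
$(rn)^\beta$ such that, for every $x\in X$,
\begin{enumerate}
\item the pieces containing $B(x,r)$ have total weight at least $1/2$;
\item the pieces cutting $B(x,r)$ have total weight at most $1/n$;
\item the pieces containing $x$ have total weight at most $2$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $R=(10r)^A$, $k=10Rn$, $\nu=\lambda_{10r}$ and $\lambda=\lambda_k$. Give
$X\times(0,1)$ the product $m$ of counting measure and Lebesgue measure. For
$p=(z,\tau)\in X\times(0,1)$ define
\[ U_p=\{y:\lambda^y(z)>\tau\},\qquad S_p=\{y:\nu^y(U_p)>1/2\}. \]
Then $S_p\subset B(z,k^A+R)$, and $k^A+R\leq(rn)^\beta$ for a suitable
$\beta=\beta(A)$. The pieces with centre $z$ are the distinct non-empty sets
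$S_{(z,\tau)}$. The weight of a piece is the measure of the set of $\tau$ which
give it.

Fix $x$ and put $t(p)=\nu^x(U_p)$. The set $\{p:y\in U_p\}$ has measure $1$ for
every $y$. The set of $p$ for which $U_p$ contains exactly one of $y,y'$ has
measure $\|\lambda^y-\lambda^{y'}\|_1\leq d(y,y')/k$. Integrating over $y$ and $y'$
with respect to $\nu^x$, we get
\[ \int t\,dm=1,\qquad \int t(1-t)\,dm\leq\frac Rk=\frac1{10n}. \]
For $y\in B(x,r)$ we have $|\nu^y(U_p)-t(p)|\leq1/20$.

If $S_p$ cuts $B(x,r)$, then $9/20\leq t(p)\leq11/20$, and so $t(1-t)\geq1/5$ at
$p$. This gives (2). If $t(p)>11/20$, then $S_p$ contains $B(x,r)$, and
\[ m\{t>11/20\}\geq1-\int_{t\leq11/20}t\,dm\geq1-\frac{20}9\cdot\frac1{10n}
\geq\frac12. \]
This gives (1). Finally $x\in S_p$ means $t(p)>1/2$, which gives (3).
\end{proof}

The next lemma will replace random choices by Borel ones. Fix an integer $L\geq2$.
Take the family of Lemma \ref{pieces} for $r=L$ and $n=2$, call its pieces
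\emph{tiles}, and put $\alpha(T)=2m(T)$. Each tile has at most
\[ V(L)=\Delta^{(2L)^\beta+1} \]
points. An \emph{$L$-budget} is a Borel function $u(T,x)>0$, defined for tiles $T$
and points $x\in T$, such that $\sum_{x\in T}u(T,x)\leq V(L)$ for every $T$. Its
\emph{value} at $x$ is
\[ \bar u(x)=\prod_{T\ni x}u(T,x)^{\alpha(T)}. \]
The constant function $1$ is a budget. By Lemma \ref{pieces} (3), every budget
satisfies
\begin{equation}\label{value}
\bar u(x)\leq V(L)^4\qquad(x\in X).
\end{equation}

\begin{lem}\label{choice}
Let $(\Omega_z)_{z\in X}$ be a Borel family of finite probability spaces, and let
$F_x:\prod_{z\in B(x,L)}\Omega_z\to(0,\infty)$ be a Borel family of functions.
Suppose that $u$ is an $L$-budget and that $\E F_x\leq\bar u(x)$ for all $x$, where
the expectation is taken for the product measure. Then there are a Borel choice
$\omega=(\omega_z)_{z\in X}$ with $\omega_z\in\Omega_z$ and an $L$-budget $u'$ such
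that $F_x(\omega)\leq\overline{u'}(x)$ for all $x$.
\end{lem}
\begin{proof}
We choose the $\omega_z$ on the parts of a $2L$-separated partition, one part after
another, and modify the budget as we go. Let $M(x)$ be the conditional expectation
of $F_x$ given the choices made so far. It is enough to preserve the inequality
$M\leq\bar u$.

Let $z$ belong to the current part and put $B=B(z,L)$. Choosing $\omega_z$
multiplies $M(x)$ by a factor $\xi(x)>0$ of mean $1$ for $x\in B$, and does not
affect the other points. Let $\mathcal{F}$ be the set of tiles containing $B$, and
put $W=\sum_{T\in\mathcal{F}}\alpha(T)$. Then $W\geq1$ by Lemma \ref{pieces} (1).
For $x\in B$ and $T\in\mathcal{F}$ set
\[ g(x)=\prod_{T\in\mathcal{F}}u(T,x)^{\alpha(T)/W},\qquad
\sigma=\sum_{x\in B}g(x),\qquad b_T=\sum_{x\in B}u(T,x). \]
H\"older's inequality gives $\sigma^W\leq\prod_{T\in\mathcal{F}}b_T^{\alpha(T)}$.
Jensen's inequality gives $\E\,\xi(x)^{1/W}\leq1$, so we can choose $\omega_z$ with
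\[ \sum_{x\in B}g(x)\xi(x)^{1/W}\leq\sigma. \]
For $T\in\mathcal{F}$ and $x\in B$, replace $u(T,x)$ by
\[ u'(T,x)=b_T\,g(x)\,\xi(x)^{1/W}/\sigma, \]
and leave all other values unchanged. Then $\sum_{x\in B}u'(T,x)\leq b_T$, and
\[ \prod_{T\in\mathcal{F}}u'(T,x)^{\alpha(T)}\geq g(x)^W\xi(x)
=\xi(x)\prod_{T\in\mathcal{F}}u(T,x)^{\alpha(T)}. \]
Hence the budget condition and the inequality $M\leq\bar u$ are both preserved.
The balls $B(z,L)$ with $z$ in the current part are disjoint, so all these
modifications can be made at the same time.
\end{proof}

The bound (\ref{value}) does not deteriorate, however many times the lemma is
applied. This is essential in what follows.

Put
\[ a=2\beta+2,\qquad b=\beta(2\beta+1)+1,\qquad q=2ab. \]
The elements of $\{1,\dots,q\}$ are called \emph{colours}. Take an integer $r_1$,
and for $j\geq1$ define
\[ r_{j+1}=r_j^a,\qquad D_j=(2r_j^2)^\beta,\qquad L_j=D_j+2r_j, \]
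\[ \delta_j=r_j^{-1/2},\qquad \varepsilon_j=\delta_j^q+2^{-r_j}. \]
We choose $r_1\geq20$ so large that the following hold for all $j\geq1$:
\begin{gather}
2L_j\leq r_j^{2\beta+1},\qquad (r_j+2)L_j\leq r_{j+1},\qquad
D_1+\dots+D_{j-1}\leq r_j/2,\label{sizes}\\
160q\delta_j\leq1,\qquad \varepsilon_jr_{j+1}^b\leq2,\qquad
200\,(4\log V(L_j)+3)\leq r_j^b-1.\label{small}
\end{gather}
This is possible because $\delta_j^qr_{j+1}^b=1$ and
$\log V(L_j)\leq2r_j^{b-1}\log\Delta$. The \emph{pieces of level $j$} are those given
by Lemma \ref{pieces} for $r=2r_j$ and $n=r_j$. They form a family of radius $D_j$.

The construction proceeds in rounds $H=1,2,\dots$. Round $H$ treats the levels
$j=H,H-1,\dots,1$ in this order. Level $j$ receives a Borel set $Z_j^H$, starting
with $Z_H^H=X$. For each colour and each $z\in X$ it selects at most one piece of
level $j$ with centre $z$. Then it passes on a set $Z_{j-1}^H$. Before explaining how
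the pieces are selected, we define this set.

For a ball $K$, each colour is either \emph{good} or \emph{bad} for $K$ at level $j$.
Initially all colours are bad. When level $j$ is treated, the status of the colour
$c$ is updated as follows.
\begin{itemize}
\item If a piece just selected in colour $c$ cuts $K$, then $c$ becomes bad. In this
case we say that $K$ \emph{is cut} in the present round.
\item If no such piece cuts $K$ but some such piece contains $K$, then $c$ becomes
good.
\item If no such piece meets $K$, the status is unchanged.
\end{itemize}
We let $Z_{j-1}^H$ be the set of $y$ such that, after this update, all colours are bad
for $B(y,r_j)$, and in addition either $y\in Z_j^H$ or $B(y,r_j)$ is cut in round $H$.

We now describe the selection at level $j$ in round $H$. Put
\[ k(x)=\lfloor d(x,Z_j^H)/L_j\rfloor\in\{0,1,\dots,\infty\}. \]
Let $w(z)=2^{-k(z)}$ if $k(z)\leq r_j$, and let $w(z)=0$ otherwise. Consider first a
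random selection, independent for different colours and centres, in which a piece $S$
with centre $z$ is selected with probability $w(z)m(S)$. The possible outcomes at $z$
form a finite probability space $\Omega_z$.

Say that $x$ is \emph{active} if $k(x)\leq r_j+1$. Only pieces with centre in
$B(x,L_j)$ can meet $B(x,2r_j)$, and such centres $z$ satisfy
$k(x)-1\leq k(z)\leq k(x)+1$. So no selected piece meets $B(x,2r_j)$ unless $x$ is
active. Say that \emph{$x$ has an alarm} if, after the update, all colours are bad for
$B(x,2r_j)$, and in addition either $k(x)=0$ or $B(x,2r_j)$ is cut in this round.

Let $h_j(x)=\delta_j^g$, where $g$ is the number of colours which are currently good
for $B(x,2r_j)$. Let $A_j(x)$ be the number of alarms that $x$ has had at level $j$ so
far, and let $N_j(x)$ be the number of rounds so far in which $x$ has been active at
level $j$. With $\kappa=1/160$, put
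\[ \Phi_j(x)=\tfrac12\,(1+h_j(x))\,(1+\kappa)^{A_j(x)}\,(1+\varepsilon_j)^{-N_j(x)}. \]
Initially $\Phi_j=1$.

\begin{lem}\label{step}
For every $x$, the expected value of $\Phi_j(x)$ after the random selection is at most
its value before the selection.
\end{lem}
\begin{proof}
If $x$ is not active, then nothing changes. Assume that $x$ is active. We drop the index
$j$, put $s=2^{-k(x)}$, and mark values after the selection with a prime. Write
$h=\prod_ch_c$, where $h_c=\delta$ if $c$ is good for $B(x,2r)$ and $h_c=1$ otherwise.
The variables $h'_c$ are independent.

On $B(x,L)$ we have $w\leq2s$. So in a given colour the ball $B(x,2r)$ is cut with
probability at most $2s/r=2s\delta^2$. It follows that
\begin{equation}\label{crude}
\E h'_c\leq(1+2s\delta)h_c,\qquad\text{and we note that}\quad
(1+2s\delta)^q\leq1+s/40
\end{equation}
by (\ref{small}). If $k(x)\leq r-1$, then also $w\geq s/2$ on $B(x,L)$. Hence, in a given
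colour, a piece containing $B(x,2r)$ is selected with probability at least
$1-e^{-s/4}\geq s/5$. A bad colour $c$ then becomes good with probability at least
$s/5-2s/r\geq s/10$, and so $\E h'_c\leq1-s/20$.

We deduce that
\begin{equation}\label{drift}
\E h'\leq(1-s/40)h+\varepsilon.
\end{equation}
Indeed, if $k(x)\leq r-1$ and some colour is bad, then $\E h'\leq(1+s/40)(1-s/20)h$. In
the remaining cases we have $h=\delta^q$ or $s\leq2^{-r}$, so that $sh\leq\varepsilon$,
and (\ref{crude}) suffices.

Next we show that an alarm has probability at most $2sh$. If $k(x)=0$, then $s=1$ and
the probability is at most $\E h'\leq2h$. Otherwise an alarm requires that the ball is
cut in one colour and that all the other colours end up bad. By (\ref{crude}), this has
probability at most $q\cdot2s\delta^2\cdot2h/\delta\leq sh$.

Since $h'=1$ whenever there is an alarm, (\ref{drift}) yields
\begin{align*}
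\E\bigl[(1+h')(1+\kappa)^{A'-A}\bigr]&=1+\E h'+2\kappa\,\Prob(\text{alarm})\\
&\leq1+h+\varepsilon\leq(1+h)(1+\varepsilon).
\end{align*}
As $N'=N+1$, the lemma follows.
\end{proof}

The actual selection is made as follows. For each level $j$ we keep an $L_j$-budget
$u_j$ with $\Phi_j\leq\bar u_j$, starting from $u_j=1$. When level $j$ is treated, let
$F_x$ be the new value of $\Phi_j(x)$, regarded as a function of the outcomes at the
centres in $B(x,L_j)$. By Lemma \ref{step} we may apply Lemma \ref{choice}. It gives a
Borel selection and a new budget for which $\Phi_j\leq\bar u_j$ still holds. This
completes the construction. At all times we have
\begin{equation}\label{bound}
\Phi_j(x)\leq V(L_j)^4\qquad(x\in X,\ j\geq1).
\end{equation}

\begin{lem}\label{finite}
For all $x\in X$ and $j\geq1$, there are at most $r_{j+1}^b$ rounds $H\geq j$ with
$d(x,Z_j^H)\leq r_{j+1}$. In particular, $x$ is active at level $j$ in at most
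$r_{j+1}^b$ rounds.
\end{lem}
\begin{proof}
The second assertion follows from the first, because $(r_j+2)L_j\leq r_{j+1}$.

We begin with an observation: if $d(x,y)\leq r_j$ for some $y\in Z_{j-1}^H$, where
$H\geq j$, then $x$ has an alarm at level $j$ in round $H$. To see this, note that
$B(y,r_j)\subset B(x,2r_j)$. A piece which cuts the smaller ball cuts the larger one. By
induction over the rounds, a colour which is good for the larger ball is good for the
smaller one. Finally, $y\in Z_j^H$ implies $k(x)=0$.

Now fix $H_0$ and count only the rounds $H\leq H_0$. We prove the first assertion by
downward induction on $j$. It is trivial for $j=H_0$. Suppose that it holds for some
$j\geq2$. Then $N_j(x)\leq r_{j+1}^b$ at the end of round $H_0$. Since
$\log(1+\kappa)\geq1/200$, it follows from (\ref{bound}) and (\ref{small}) that
\[ A_j(x)\leq200\,\bigl(4\log V(L_j)+\log2+\varepsilon_jr_{j+1}^b\bigr)\leq r_j^b-1. \]
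By the observation, at most $r_j^b-1$ rounds $H$ with $j\leq H\leq H_0$ satisfy
$d(x,Z_{j-1}^H)\leq r_j$. Adding the round $H=j-1$, we obtain the assertion for $j-1$.
\end{proof}

Consequently, the status of each colour for $B(x,r_j)$ at level $j$ is eventually
constant. We call this its \emph{final} status.

\begin{lem}\label{often}
For every $x\in X$ there are infinitely many $j$ such that some colour is finally good
for $B(x,r_j)$ at level $j$.
\end{lem}
\begin{proof}
Let $t_j$ be the last round $H$ with $x\in Z_j^H$. It exists by Lemma \ref{finite} and
because $Z_j^j=X$, and we have $t_j\geq j$.

Suppose that $j\geq2$ and that all colours are finally bad for $B(x,r_j)$. Let $H$ be the
first round, among those not earlier than $t_j$, after which all colours are bad for this
ball. If $H=t_j$, then $x\in Z_j^H$. If $H>t_j$, then some colour turned from good to bad
in round $H$, so the ball was cut. In both cases $x\in Z_{j-1}^H$, and therefore
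$t_{j-1}\geq t_j$.

If this happened for all $j>j_0$, we would have $t_{j_0}\geq t_j\geq j$ for all $j>j_0$,
which is absurd.
\end{proof}

Call a map $\theta:X\to X$ \emph{bounded} if $\sup_xd(x,\theta(x))<\infty$. The results
of this section add up to the following theorem.

\begin{thm}\label{summary}
Suppose that a Borel graph of bounded degree on $X$ satisfies \textup{(P)}. Then there
are an integer $q$, depending only on $A$, and bounded Borel maps $\theta^c_H:X\to X$,
for $1\leq c\leq q$ and $H\geq1$, with the following properties.
\begin{enumerate}
\item For every $x$ there is a colour $c$ such that, for each $y$ in the connected
component of $x$, we have $\theta^c_H(x)=\theta^c_H(y)$ for all large $H$.
\item Suppose moreover that the graph is the Schreier graph of a free action $\phi$ of a
finitely generated group $G$ by homeomorphisms of a Cantor set, and that $\lambda_n^x$ is
the image under $g\mapsto\phi^g(x)$ of a measure on $G$ which does not depend on $x$. Then
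we can take $\theta^c_H(x)=\phi^{g(x)}(x)$ with $g=g^c_H:X\to G$ locally constant.
\end{enumerate}
In particular, the connectedness relation of the graph is hyperfinite.
\end{thm}
\begin{proof}
For $j\leq H$ we define a map $\pi^c_{j,H}:X\to X$. Given $y$, look at the last round up
to $H$ in which a piece containing $y$ was selected at level $j$ in colour $c$. Let
$\pi^c_{j,H}(y)$ be the centre of that piece. If there are several such pieces in that
round, take the centre which comes first in a fixed ordered $2D_j$-separated partition.
If there is no such round, put $\pi^c_{j,H}(y)=y$. This map moves points by at most $D_j$.
It is constant on $B(x,r_j)$ whenever $c$ is good for this ball after round $H$. Put
\[ \theta^c_H=\pi^c_{H,H}\circ\dots\circ\pi^c_{2,H}\circ\pi^c_{1,H}. \]

Fix $x$. By Lemma \ref{often}, there is a colour $c$ which is finally good for $B(x,r_j)$
for infinitely many $j$. Given $y$ in the component of $x$, take such a $j$ with
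$d(x,y)\leq r_j/2$. By (\ref{sizes}), the first $j-1$ factors of $\theta^c_H$ send both
$x$ and $y$ into $B(x,r_j)$. For all large $H$ the next factor is constant on this ball.
This proves (1).

In the situation of (2), the pieces with centre $z$ are the images under
$g\mapsto\phi^g(z)$ of finitely many fixed subsets of $G$, with fixed weights. Separated
partitions can be taken clopen, and choices from finite sets can be made by using an
enumeration of $G$. Each step of the construction then computes its output at $x$, in
group coordinates, from locally constant data on a ball of fixed radius about $x$. Only
finitely many steps are needed to reach the end of round $H$. This proves (2).

Finally, let $E^c_m$ be the set of pairs $(x,y)$ with $\theta^c_H(x)=\theta^c_H(y)$ for
all $H\geq m$. These Borel equivalence relations have finite classes and increase with
$m$, so $E^c=\bigcup_mE^c_m$ is hyperfinite. Let $X_c$ be the union of the components
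which consist of a single $E^c$-class. The sets $X_1,\dots,X_q$ are Borel and invariant,
and they cover $X$ by (1). Hence the connectedness relation is hyperfinite.
\end{proof}

\section{Absorption of tail relations}

All equivalence relations in this section are on a Cantor set $X$. A closed set is called
\emph{$\cS$-transversal} if it meets each $\cS$-class at most once. If $\cS$ is a minimal
AF relation, such a set is $\cS$-thin, because all classes are infinite. It is also
$\cS$-\'etale in the sense of \cite{GPS2}, because the restriction of $\cS$ to it is the
diagonal. We use the following known results.

\begin{thm}\label{known}
Let $\cS$ and $\cS'$ be minimal AF equivalence relations on $X$.
\begin{enumerate}
\item \textup{(\cite{GPS1,GPS2})} $\cS$ is isomorphic to tail equivalence on a simple
Bratteli diagram, and is orbit equivalent to the orbit relation of a minimal
homeomorphism.
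\item \textup{(\cite[Theorem 2.3]{GPS1})} If $\cS$ and $\cS'$ have the same invariant
probability measures, then they are orbit equivalent.
\item \textup{(A special case of \cite[Lemma 4.15]{GPS2})} Every homeomorphism between
two closed $\cS$-transversal sets extends to a homeomorphism of $X$ carrying $\cS$ onto
itself.
\end{enumerate}
\end{thm}

The first lemma is modelled on the splitting theorem of \cite{M3}. The difference is that
$Y$ is not assumed to be \'etale.

\begin{lem}\label{split}
Let $\cT$ be a minimal AF relation and let $Y$ be a closed $\cT$-thin set. Then there is
a minimal open AF subrelation $\cS\subset\cT$, with the same invariant probability
measures, such that $Y$ is $\cS$-transversal and $\cT=\cS\vee(\cT|Y)$.
\end{lem}
\begin{proof}
We construct compact open subrelations $\cT_n$ increasing to $\cT$, clopen sets $V_n$
decreasing to $Y$, and an increasing sequence of compact open subrelations
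$\cS_n\subset\cT_n$, with the following properties.
\begin{itemize}
\item[(a)] Each $\cS_n$-class meets $V_n$ at most once.
\item[(b)] Let $C$ be a $\cT_k$-class, where $k\leq n$. If $C$ misses $V_n$, then $C$ lies
in a single $\cS_n$-class. Otherwise every point of $C$ is $\cS_n$-equivalent to a point
of $C\cap V_n$.
\item[(c)] For $n\geq1$, each $\cS_n$-class contains a $\cT_{n-1}$-class.
\end{itemize}
Let $\cT_0=\cS_0$ be the diagonal and let $V_0=X$.

Suppose that stage $n$ is done, and let $M$ be the largest size of a $\cT_n$-class. By
compactness of the set of invariant measures, there is a clopen neighbourhood
$V_{n+1}\subset V_n$ of $Y$, as small as we please, whose measure is less than $1/(2M)$ for
every $\cT$-invariant probability measure. Along an exhaustion of $\cT$, every limit of
uniform measures on classes is $\cT$-invariant. So we can take $\cT_{n+1}\supset\cT_n$ so
large that each of its classes $C$ satisfies $|C\cap V_{n+1}|\leq|C|/(2M)$. Then $C$
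contains at least $|C\cap V_{n+1}|$ classes of $\cT_n$ which miss $V_{n+1}$.

For each $k\leq n$, mark a point of $V_{n+1}$ in every $\cT_k$-class which meets $V_{n+1}$.
We enlarge $\cS_n$ in three steps.
\begin{itemize}
\item Let $v\in V_n\setminus V_{n+1}$ be such that $\cT_n[v]$ meets $V_{n+1}$. Take the
least $k$ for which $\cT_k[v]$ meets $V_{n+1}$, and join the class of $v$ to the class of
the marked point of $\cT_k[v]$.
\item Make each $\cT_{n+1}$-class which misses $V_{n+1}$ into a single class.
\item In every other $\cT_{n+1}$-class $C$, join each $\cT_n$-class missing $V_{n+1}$, as a
whole, to one point of $C\cap V_{n+1}$. Do this so that every such point receives at least
one of them.
\end{itemize}
All choices can be made constant on the clopen towers of a sufficiently fine tower
partition for $\cT_{n+1}$. So the resulting relation $\cS_{n+1}$ is compact and open.

Properties (a) and (c) are clear. To check (b), let $C$ be a $\cT_k$-class with $k\leq n$.
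If $C$ misses $V_n$, there is nothing to prove. If $C$ meets $V_{n+1}$, then each
$v\in C\cap V_n$ is now equivalent to a point of $C\cap V_{n+1}$. If $C$ meets $V_n$ but not
$V_{n+1}$, then either all $v\in C\cap V_n$ are joined to the same marked point, or the
whole $\cT_n$-class containing $C$ lies in one $\cS_{n+1}$-class. Thus (b) holds for
$k\leq n$. The case $k=n+1$ follows from the case $k=n$ and the last two steps.

Put $\cS=\bigcup_n\cS_n$. By (a), $Y$ is $\cS$-transversal. For a fixed $\cT_k$-class $C$ we
have $C\cap V_n=C\cap Y$ for large $n$, so (b) gives $\cT=\cS\vee(\cT|Y)$. Since $\cT$ is
minimal, a given non-empty open set meets all $\cT_n$-classes once $n$ is large. Hence (c)
shows that $\cS$ is minimal. An $\cS$-invariant probability measure vanishes on $Y$, and
therefore on its $\cS$-saturation. Outside this saturation $\cS$ and $\cT$ have the same
classes, so the measure is $\cT$-invariant.
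\end{proof}

An equivalence relation $\cQ$ on a compact set $Y$ is called a \emph{tail relation} if there
are finite sets $F_n$ and a continuous injection $f:Y\to\prod_{n\geq1}F_n$ such that
$(y,y')\in\cQ$ exactly when $f(y)$ and $f(y')$ differ in only finitely many coordinates.
The restriction of a tail relation to a closed subset is again a tail relation.

\begin{lem}\label{absorb}
Let $\cS$ be a minimal AF relation, let $Y$ be a closed $\cS$-transversal set and let $\cQ$
be a tail relation on $Y$. Then $\cS\vee\cQ$ is orbit equivalent to $\cS$.
\end{lem}
\begin{proof}
Let $f$ and $F_n$ be as in the definition. Represent $\cS$ by a simple Bratteli diagram.
Telescope it so that any two vertices on the levels $n-1$ and $n$ are joined by at least
$2|F_n|$ edges. Choose a vertex $v_n$ on each level, and identify $F_n$ with a set of edges
from $v_{n-1}$ to $v_n$. Then $\prod_nF_n$ becomes a closed subset of $X$. It is $\cS$-thin,
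because it uses at most the fraction $2^{-n}$ of the finite paths ending at $v_n$. So
$Y'=f(Y)$ is closed and $\cS$-thin, and $f$ carries $\cQ$ onto $\cS|Y'$.

Apply Lemma \ref{split} to $\cS$ and $Y'$, and call the resulting subrelation $\cS'$. By
Theorem \ref{known} (2), there is a homeomorphism $h$ carrying $\cS$ onto $\cS'$. Both $h(Y)$
and $Y'$ are $\cS'$-transversal. By Theorem \ref{known} (3), the map
$f\circ h^{-1}:h(Y)\to Y'$ extends to a homeomorphism $g$ of $X$ preserving $\cS'$. Now
$g\circ h$ carries $\cS$ onto $\cS'$ and agrees with $f$ on $Y$. It therefore carries
$\cS\vee\cQ$ onto $\cS'\vee(\cS|Y')=\cS$.
\end{proof}

\section{The main result}

Let $G$ be a group with a finite symmetric generating set $\Sigma$.

\begin{lem}\label{reiter}
Suppose that $G$ satisfies \textup{(F)} or \textup{(R)}. Then there is an integer $A$ such
that, for every $n\geq2$, some probability measure $\lambda_n$ on the ball of radius $n^A$
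about $e$ satisfies $\|\lambda_n*\delta_s-\lambda_n\|_1\leq1/n$ for all $s\in\Sigma$.
Consequently the Schreier graph of every Borel action of $G$ satisfies \textup{(P)}.
\end{lem}
\begin{proof}
Assume (F), and take a set $F$ realizing $\Fol(n)$. We work in the right Cayley graph and
remove clusters from $F$ one at a time. In the graph induced on the remaining set, grow a
ball until the next sphere has at most $1/n$ times its size, and remove this ball. Its
radius is at most $2n\log|F|\leq2n^{C+1}$. In total, at most $|\Sigma||F|/n$ edges join
different clusters. Hence some cluster $K$ satisfies
\[ \sum_{s\in\Sigma}|Ks\setminus K|\leq3|\Sigma||K|/n. \]
Translate $K$ on the left so that it contains $e$, and take the uniform measure on it.
Replacing $n$ by $6|\Sigma|n$ gives the first assertion.

Assume (R), and put $f_k=\mu^{*k}$, so that $\|f_k\|_2^2=\mu^{*2k}(e)$. For some $k<n$ we have
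$\|f_{k+1}\|_2^2\geq(1-Cn^{\gamma-1})\|f_k\|_2^2$. Moreover
\[ \|f_k\|_2^2-\|f_{k+1}\|_2^2=\frac12\sum_g\mu^{*2}(g)\,\|f_k*\delta_g-f_k\|_2^2, \]
and the support of $\mu^{*2}$ generates $G$. By the Cauchy--Schwarz inequality, the
probability measure $\lambda=f_k^2/\|f_k\|_2^2$ satisfies
$\|\lambda*\delta_s-\lambda\|_1=O(n^{(\gamma-1)/2})$. It is supported on a ball of radius
$O(n)$. Replacing $n$ by a suitable power of $n$ gives the first assertion.

For the last assertion, let $\lambda_n^x$ be the image of $\lambda_n$ under $g\mapsto gx$.
Then $\lambda_n^{sx}$ is the image of $\lambda_n*\delta_s$ under the same map.
\end{proof}

Glasner and Liu \cite[Theorem E]{GL} proved that every free action $\phi$ of a countably
infinite amenable group on a Cantor set is almost finite. By \cite[Theorem 10.2]{K}, this
means the following. For each finite $K\subset G$ and each $\varepsilon>0$, there is a compact
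open subrelation of $\cR_\phi$ each of whose classes $C$ is
\emph{$(K,\varepsilon)$-invariant}, that is, $\phi^K(x)\subset C$ for all but at most
$\varepsilon|C|$ points $x\in C$.

\begin{lem}\label{core}
Let $(X,\phi)$ be a Cantor minimal $G$-system with $G$ amenable. Then there are a minimal AF
subrelation $\cS\subset\cR_\phi$, with the same invariant probability measures, and a closed
$\cS$-transversal set $Y$ such that $\cR_\phi=\cS\vee(\cR_\phi|Y)$.
\end{lem}
\begin{proof}
Let $K_n$ be the ball of radius $n$ in $G$. We first find compact open subrelations
$\cT_2\subset\cT_3\subset\cdots$ such that the $\cT_n$-classes are $(K_n,1/n)$-invariant.
Given $\cT_n$, choose a base point in each of its classes in a continuous way. Take a compact
open subrelation $\mathcal{P}$ with $(K,\varepsilon)$-invariant classes, and declare two points
to be $\cT_{n+1}$-equivalent when their base points are $\mathcal{P}$-equivalent. Each
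$\cT_{n+1}$-class differs from a $\mathcal{P}$-class only within a distance of its boundary
which is bounded in terms of $\cT_n$. So it is $(K_{n+1},1/(n+1))$-invariant if $K$ is large
enough and $\varepsilon$ is small enough.

Put $\cT=\bigcup_n\cT_n$. Every $\cT_n$-class contains a set of the form $\phi^{K_n}(x)$, so
$\cT$ is minimal. Put
\[ Y_n=\{x:\phi^\Sigma(x)\not\subset\cT_n[x]\},\qquad Y=\bigcap_nY_n. \]
The set $Y_n$ is clopen and occupies at most the fraction $1/n$ of each $\cT_n$-class. Hence
$Y$ is closed and $\cT$-thin. If $s\in\Sigma$ and $(x,\phi^s(x))\notin\cT$, then both $x$ and
$\phi^s(x)$ lie in $Y$. Therefore $\cR_\phi=\cT\vee(\cR_\phi|Y)$, and every $\cT$-invariant
probability measure is $\cR_\phi$-invariant. It remains to apply Lemma \ref{split} to $\cT$
and $Y$.
\end{proof}

\begin{lem}\label{coding}
Let $\phi$ be a free action of $G$ on a Cantor set $X$, and let $\theta_n(x)=\phi^{g_n(x)}(x)$
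for $n\geq1$, where each $g_n:X\to G$ is locally constant. Then
\[ \cQ=\{(x,y):\theta_n(x)=\theta_n(y)\text{ for all large }n\} \]
is a tail relation contained in $\cR_\phi$.
\end{lem}
\begin{proof}
The inclusion $\cQ\subset\cR_\phi$ is clear. Put $g_0=e$ and $\theta_0=\operatorname{id}$, and
fix a compatible metric on $X$. For $n\geq1$ the set
$\{g_m(x)g_n(x)^{-1}:x\in X,\ m\leq n\}$ is finite. Choose a finite clopen partition
$\mathcal{P}_n$ of $X$ such that the elements of this set map each cell to a set of diameter
less than $1/n$. Let $f_n(x)$ be the pair consisting of $g_n(x)g_{n-1}(x)^{-1}$ and the cell of
$\mathcal{P}_n$ containing $\theta_n(x)$. Then $f_n$ is locally constant.

If $\theta_n(x)=\theta_n(y)$ for all $n\geq m$, then $f_n(x)=f_n(y)$ for all $n>m$, by freeness.
Conversely, suppose that $f_n(x)=f_n(y)$ for all $n>m$. For each such $n$, one and the same group
element sends $\theta_n(x)$ to $\theta_m(x)$ and $\theta_n(y)$ to $\theta_m(y)$. So $\theta_m(x)$
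and $\theta_m(y)$ are within $1/n$ of each other. Hence they are equal, and the same holds for
every index larger than $m$. The case $m=0$ shows that $(f_n)_n$ is injective.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $G$ be a finitely generated group satisfying \textup{(F)} or \textup{(R)}.
\begin{enumerate}
\item There is an integer $q$, depending only on $G$, with the following property. For every
Cantor minimal $G$-system $(X,\phi)$ there are minimal homeomorphisms $\psi_1,\dots,\psi_q$ of $X$
such that $\cR_{\psi_c}\subset\cR_\phi$ for all $c$, and every $\phi$-orbit is an orbit of at
least one $\psi_c$. Each $\psi_c$ has the same invariant probability measures as $\phi$.
\item The orbit relation of every Borel action of $G$ on a standard Borel space is hyperfinite.
\end{enumerate}
\end{thm}
\begin{proof}
Part (2) follows from Lemma \ref{reiter} and Theorem \ref{summary}.

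For (1), take $q$ and the maps $\theta^c_H$ from Theorem \ref{summary} (2). Let $\cQ_c$ be the
tail relation which Lemma \ref{coding} associates with the sequence $(\theta^c_H)_H$. By Theorem
\ref{summary} (1), every $\phi$-orbit is a single $\cQ_c$-class for some $c$.

The group $G$ is amenable by Lemma \ref{reiter}, so we can take $\cS$ and $Y$ as in Lemma
\ref{core}. Put
\[ \cR_c=\cS\vee(\cQ_c|Y). \]
By Lemma \ref{absorb}, $\cR_c$ is orbit equivalent to $\cS$. By Theorem \ref{known} (1), it is the
orbit relation of a minimal homeomorphism $\psi_c$ of $X$. Since $\cS\subset\cR_c\subset\cR_\phi$,
these three relations have the same invariant probability measures.

Let $O$ be a $\phi$-orbit, and choose $c$ such that $O$ is a single $\cQ_c$-class. Then $\cQ_c$
and $\cR_\phi$ agree on $O\cap Y$. As $\cR_\phi=\cS\vee(\cR_\phi|Y)$, we conclude that $O$ is a
single $\cR_c$-class.
\end{proof}

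By the classification in \cite{DJK}, it follows also that every Cantor minimal $G$-system is Borel
orbit equivalent to a Cantor minimal $\Z$-system, for instance to $(X,\psi_1)$.

We close with the examples announced in the introduction. By \cite{PSC}, condition (R) does not
depend on the choice of $\mu$, and it passes to finitely generated subgroups and to finite
extensions. It holds whenever the Shannon entropy $H(\mu^{*n})$ is $O(n^\gamma)$ for some
$\gamma<1$, because $\mu^{*2n}(e)\geq\exp(-H(\mu^{*n}))$ by Jensen's inequality.
\begin{itemize}
\item The wreath products $\Z\wr\Z^d$ and $(\Z/m\Z)\wr\Z^d$ satisfy (F); see \cite{E}.
\item Finitely generated groups generated by bounded automata satisfy (R), by the entropy estimate
and the embedding theorem of \cite{BKN}. The first Grigorchuk group and the Basilica group belong to
this class.
\item Consider an infinite minimal subshift over $\Z$ with word complexity $O(n^\alpha)$ for some
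$\alpha<2$, such as a Sturmian subshift. The commutator subgroup of its topological full group is
finitely generated, infinite and simple \cite{M2}. It satisfies (R) by the entropy estimate of
\cite{MB}.
\end{itemize}

\end{document}
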